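\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\bdry}{\partial}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title[Undecidability of Legendrian and transverse isotopy]{Undecidability of Legendrian and transverse isotopy in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a universally tight contact structure on a closed hyperbolic $3$-manifold for which no algorithm can tell whether two Legendrian knots, or two transverse knots, are isotopic.
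\end{abstract}
\maketitle

Colin, Giroux and Honda \cite{CGH1,CGH2} showed that a closed atoroidal 3-manifold has finitely many tight contact structures up to isotopy, and that the standard 3-sphere has finitely many Legendrian knots with a given knot type and Thurston--Bennequin invariant. Dynnikov and Prasolov \cite{DP} later found an algorithm which compares Legendrian or transverse knots in the standard 3-sphere. In this note we prove that knots admit no such classification in general, even in an atoroidal manifold:

\begin{thm}\label{main}
There is a closed hyperbolic 3-manifold $V$ with a universally tight contact structure $\xi$ such that the isotopy problems for Legendrian knots and for transverse knots in $(V,\xi)$ are both undecidable. They remain undecidable within one knot type of genus one, with the classical invariants fixed.
\end{thm}

Here a Legendrian knot is given by its front in a fixed contact surgery diagram, and a transverse knot is given as a Legendrian push-off. We will deduce Theorem~\ref{main} in Section~\ref{word} from the following:

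\begin{thm}\label{group}
Let $G$ be a finitely presented group. There exist a closed hyperbolic $V$, a universally tight $\xi$, a transverse knot $T$ of genus one and self-linking number $1$, and a homomorphism $g\mapsto [f_g]$ from $G$ to $\pi_0(Cont(V,\xi))$, such that:
\be
\item every $f_g$ is smoothly isotopic to the identity;
\item $f_g(T)$ and $f_h(T)$ are transversely isotopic if and only if $g=h$.
\ee
\end{thm}

If $L$ is a Legendrian knot with positive push-off $T$, then the knots $f_g(L)$ are also pairwise non-isotopic. They have contactomorphic complements, so there is no conflict with the finiteness theorem for manifolds with boundary in \cite{CGH2}. Smoothly trivial contactomorphisms which are nontrivial in $\pi_0(Cont)$ are known on circle bundles \cite{GM} and on connected sums \cite{FM}, and infinite families of knots with equal classical invariants are known in overtwisted manifolds \cite{Et}. We know of no such family in the literature for a tight structure on a closed hyperbolic manifold.

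All contact structures are positive and cooriented, and all knots are oriented. We freely use convex surface theory \cite{Gi1,Ho1} and the uniqueness of the tight structure on the ball \cite{El1}. Diffeomorphisms of a handlebody, and compact families of contact structures on it, are fixed near the boundary. A tight handlebody with convex boundary is {\em standard} if it is cut into balls by disks whose boundaries meet the dividing set twice. It is then a product sutured manifold, and its tight structure is determined by the characteristic foliation on the boundary.

If $H$ has convex boundary, $\widehat H$ denotes $H$ with an invariant collar $\bdry H\times[0,\infty)$ added. If $H\subset Y$ is $\pi_1$-injective, $Y_H$ is the cover with group $\pi_1(H)$; it contains a preferred copy of $H$. Given contact manifolds $Y$, $Y'$ which both contain $H$, we say that $Y$ {\em collapses to} $Y'$ if every relatively compact open subset of $int(Y)$ containing $H$ has a contact embedding into $int(Y')$ which is the identity on $H$. This relation is transitive. We also use it with $H=\emptyset$. A manifold which collapses to a tight manifold is tight.

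\s\n
{\bf First Reduction:} Theorem~\ref{group} follows from two independent results. The first is proved in Sections~\ref{circuits}--\ref{locking} and the second in Sections~\ref{absorb}--\ref{closing}.

\begin{thm}\label{handlebody}
Let $G$ be a finitely presented group. There exist a universally tight handlebody $(H,\xi_0)$ with convex boundary, a noncontractible transverse knot $T\subset H$ of genus one and self-linking number $1$, and a homomorphism $g\mapsto[f_g]$ from $G$ to $\pi_0(Cont(H,\xi_0))$, such that $f_g(T)$ is transversely isotopic to $T$ only when $g=1$.
\end{thm}

\begin{thm}\label{embedding}
Every universally tight handlebody $H$ of positive genus with convex boundary embeds in a closed, hyperbolic, universally tight $(V,\xi)$, so that $\pi_1(H)$ is a malnormal subgroup of $\pi_1(V)$ and $V_H$ collapses to $\widehat H$.
\end{thm}

Indeed, extend the $f_g$ to $V$ by the identity. They are smoothly trivial because $Diff(H)$ is contractible \cite{Ha1,Ha2}. Suppose $T$ is transversely isotopic to $f_g(T)$ in $V$, and lift the isotopy to $V_H$, starting from $T\subset H$. By malnormality, $H$ is the only component of its preimage which is not simply connected, so the lift ends at $f_g(T)\subset H$. Its track is compact. We may therefore embed it in $\widehat H$, and then push it into $H$ by shrinking the collar. Hence $g=1$.

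\section{Circuits and handlebodies}\label{circuits}

We will store a Boolean variable in the position of a bypass. The gates below are modeled on the constraint logic of Hearn and Demaine \cite{HD}. The obstruction which makes them work is the pinwheel of Honda, Kazez and Mati\'c \cite{HKM2}.

\begin{defn}
A {\em circuit} consists of a finite set $E$ of variables and a finite set of gates. A {\em gate} is a list $(\ell_1,\dots,\ell_k)$ of {\em literals} $e$ or $1-e$, $e\in E$, and has one of three types:
\be
\item A {\em clause} ($k\geq 2$) requires that some $\ell_i$ be true.
\item A {\em fan} ($k\geq 2$) requires that $\ell_k$ be true or that all of $\ell_1,\dots,\ell_{k-1}$ be true.
\item A {\em lock} ($k=1$) requires nothing.
\ee
The literals $e$ and $1-e$ each occur exactly once, and in different gates.
\end{defn}

At a point of $[0,1]^E$, a literal is {\em true} if it equals $1$. Let $X\subset[0,1]^E$ be the set of points which satisfy all the gates. Making a literal true never violates its gate, so $X$ is the union of those faces of the cube whose vertices all lie in $X$.

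\begin{lemma}\label{circuit}
For every finitely presented $G$ there is a circuit with a single lock $(w)$, and a vertex $s_0$ of $X\cap\{w=1\}$, such that $X$ is connected, $\pi_1(X)\cong G$, and the component of $s_0$ in $X\cap\{w=1\}$ is contractible.
\end{lemma}

\begin{proof}
Take a connected simplicial complex $\mathcal K$ with fundamental group $G$ and vertices $0,\dots,n$, $n\geq 2$, in which $0$ is adjacent only to $1$. Let $J$ range over the sets of vertices which do not span a simplex. The variables are $w$, the $x_i$, and the $y_{i,J}$ for $i\in J$. The gates are the lock $(w)$, the clause $(x_0,\dots,x_n)$, a clause $(y_{i,J})_{i\in J}$ for each $J$, and a fan for each $i$. The last literal of this fan is $1-x_i$. The others are the $1-y_{i,J}$, together with $1-w$ if $i=1$. Thus $X$ is defined by
$$\max_i x_i=1,\qquad \max_{i\in J}y_{i,J}=1,\qquad x_iy_{i,J}=0,\qquad x_1w=0.$$

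The projection to the $x$-coordinates maps $X$ onto the set of $x$ with $\max x_i=1$ whose support spans a simplex. This set is homeomorphic to $\mathcal K$. Each fiber is star-shaped about the point where all the coordinates which are not forced to vanish equal $1$. A piecewise linear surjection of compact polyhedra with contractible fibers is a homotopy equivalence \cite{Sm}, so $X\simeq\mathcal K$.

Let $s_0$ be the center of the fiber over the vertex $0$. If $w=1$ then $x_1=0$, and the vertex $0$ is an isolated point of $\mathcal K\cap\{x_1=0\}$. Hence the component of $s_0$ in $X\cap\{w=1\}$ lies in one fiber and is star-shaped about $s_0$.
\end{proof}

Fix this circuit. Consider a disk with six marked boundary points, whose three positive boundary intervals are labeled $p,t,f$. There are three dividing sets made of three parallel arcs. Each one connects two of the labeled intervals, and we denote them by $pt$, $pf$, $tf$. From either side, such a disk admits exactly one nontrivial bypass attachment which creates no closed curve. The attachment from one side permutes the three dividing sets cyclically, and the attachment from the other side is its inverse.

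Now take triangles in $S^2$ which meet only at vertices, each with its vertices labeled $(p,t,f)$, and choose one side of each. Let $\Gamma$ be the boundary of a regular neighborhood of the graph formed by all the vertices and the chosen sides. The choices affect $\Gamma$ only in disjoint disks, one for each triangle, where we see the dividing set $pt$, $pf$ or $tf$.

To each gate we assign such a sphere, with one triangle per literal. The side $pt$ means {\em true} and the side $pf$ means {\em false}. For a clause or a fan we use a wheel with hub $o$, rim $u_1,\dots,u_k$, and triangles $ou_iu_{i+1}$, $i\in\Z/k$. (Double the spokes to separate the triangles.) The labels $(p,t,f)$ of the $i$th triangle are:
$$\begin{array}{ll}
\mbox{clause:}& (u_i,o,u_{i+1});\\
\mbox{fan:}& (u_i,u_{i+1},o)\mbox{ if } i<k,\mbox{ and }(o,u_k,u_1)\mbox{ if } i=k.
\end{array}$$
For the lock we use one triangle, and add to the graph a permanent edge from $t$ to $f$ outside it. On each sphere all the triples $(p,t,f)$ have the same cyclic orientation. We can therefore orient the ball it bounds so that a bypass attached from the inside acts on every disk by $pt\to pf\to tf$.

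\begin{lemma}\label{gates}
Assign a truth value to each literal of a gate. Then $\Gamma$ is connected if and only if the gate is satisfied. In that case, changing one disk from $pf$ to $tf$ disconnects $\Gamma$.
\end{lemma}

\begin{proof}
$\Gamma$ is connected if and only if the graph is a tree. For the lock this holds for both truth values. In a clause or a fan, orient each chosen side away from $p$. All vertices but one have exactly one outgoing arrow, so the graph is a tree unless it has a directed cycle. In a clause the only possible cycle is the rim, and it occurs when all the literals are false. In a fan a cycle must contain $o\to u_1$, so $\ell_k$ is false; the arrows then lead back to $o$ if and only if some other literal is false.

For the last assertion, delete the side $pf$ from the tree. Both $pf$ and $pt$ reconnect the two components, so $t$ and $f$ lie in the same one. Hence $tf$ closes a cycle.
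\end{proof}

We add two contact 1-handles to the ball of the lock. Number the marked points of its disk cyclically, so that $p$ is the interval from $1$ to $2$ and $t$ is the interval from $3$ to $4$. The dividing arcs are then
\begin{equation}\label{arcs}
\mbox{outside: }12,36,45;\qquad \mbox{true: }23,14,56;\qquad \mbox{false: }61,25,34.
\end{equation}
The first handle has its feet on the outside arcs $12$ and $45$. The second joins the two dividing arcs which run along the first. Call the resulting genus two handlebody $Y$.

A {\em neck} $D\times[0,1]$ is the layer created by a nontrivial bypass attachment to a disk with three parallel arcs; it is invariant near $\bdry D\times[0,1]$. For each variable $e$ take a neck. Glue $D\times\{0\}$ to the disk of the literal $e$ and $D\times\{1\}$ to the disk of the literal $1-e$, both disks being false. (We first create Legendrian corners along their boundaries. A half-turn of the disk exchanges the signs of its regions, so the coorientations can be matched.) This gives a handlebody $H$, with a germ of contact structure along its convex boundary.

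A {\em section} of a neck is a convex disk in it bounded by some $\bdry D\times\{z\}$. It has {\em value} $i\in\{0,1\}$ if its dividing set is that of $D\times\{i\}$ in the model. Crossing the neck undoes a bypass attachment from inside the adjacent ball. So a section of value $i$ presents the literals $e$ and $1-e$ to their gates with the truth values they have at $e=i$.

We recall Honda's gluing theorem. Let a handlebody with convex boundary be cut into balls by disks with Legendrian boundary. A {\em state} is a choice of dividing set on each disk. It is {\em good} if each ball has a connected dividing set; we then obtain a contact structure by filling in tight balls. A {\em move} from a good state is a nontrivial bypass attachment to a disk, made from inside an adjacent ball, which leaves the dividing set of that ball connected.

\begin{thm}[Honda \cite{Ho2}]\label{honda}
If all the states which can be reached from a good state $s$ by moves are good, then the contact structure of $s$ is tight. In that case, every state which defines an isotopic contact structure can be reached from $s$.
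\end{thm}

This is stated in \cite{Ho2} for one ball. The general case follows by joining the balls with contact 1-handles.

Let $\xi_0$ be the contact structure on $H$ given by the state $s_0$, taken to be invariant along each neck. Let $\TT$ be the space of contact structures on $H$ isotopic to $\xi_0$.

\begin{prop}\label{states}
$\xi_0$ is universally tight. If $\xi\in\TT$ and we choose a $\xi$-convex section in each neck, then every section has value $0$ or $1$, and these values form a vertex of $X$.
\end{prop}

\begin{proof}
Cut along one section per neck and along the cocores of the two handles of $Y$. The cocores admit no moves. By Lemma~\ref{gates}, the vertices of $X$ are good states, and a move from one of them can only turn a true literal false while keeping its gate satisfied. The opposite literal becomes true, so its gate also stays satisfied. Hence moves never leave $X$, and Theorem~\ref{honda} applies.

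A finite cover of $H$ is assembled from copies of the same balls and necks, and is tight for the same reason. Since $\pi_1(H)$ is residually finite, the universal cover is tight.
\end{proof}

\section{Loops of contact structures}

For a standard handlebody the space of tight contact structures is weakly contractible \cite{FMP}. We now show that our $\TT$ contains the loops of $X$.

Let $U_e^i\subset\TT$ be the set of $\xi$ for which the neck of $e$ has a section of value $i$. Convexity is an open condition and can be achieved by a perturbation, so $U_e^0$ and $U_e^1$ form an open cover of $\TT$. Using a metric for the $C^\infty$-topology, choose a continuous $\rho_e:\TT\to[0,1]$ with
$$\{\rho_e<1\}=U_e^0,\qquad \{\rho_e>0\}=U_e^1.$$
Put $\rho=(\rho_e)_{e\in E}$. Each vertex of the smallest face containing $\rho(\xi)$ is realized by a choice of sections. By Proposition~\ref{states}, $\rho$ maps $\TT$ to $X$.

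For a face $Q$ of $X$, let $st(Q)$ be the union of the interiors of the faces of $X$ which contain $Q$. It is contractible.

\begin{prop}\label{section}
There is a map $\sigma:X\to\TT$ with $\sigma(s_0)=\xi_0$, such that $\rho\circ\sigma$ is homotopic to the identity. Moreover $\rho(\xi_0)\in st(s_0)$.
\end{prop}

\begin{proof}
Given a face $Q$ of $X$, define $Z_Q\subset H$ as follows. It contains $D\times\{i\}$ in the neck of $e$ if $e\equiv i$ on $Q$, and it contains the whole neck if $e$ varies on $Q$. It also contains the two cocores in $Y$. Let $\TT_Q$ be the space of contact structures which agree with the models near $\bdry H\cup Z_Q$ and are tight on each complementary ball.

On the boundary of such a ball, a literal is true exactly when it is identically $1$ on $Q$. The center of $Q$ lies in $X$, so the dividing set is connected and $\TT_Q\neq\emptyset$. The space of tight contact structures on a ball which agree with a given one near the boundary is weakly contractible. (This was stated in \cite{El1} and is proved in \cite{EM} for $\R^3$; the interior of a tight ball is the standard $\R^3$ by \cite{El2}.) Hence $\TT_Q$ is weakly contractible.

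If $Q'$ is a facet of $Q$, then passing from $Z_Q$ to $Z_{Q'}$ attaches a bypass to one tight ball. The dividing set stays connected, so the bypass is trivial and the larger ball is tight. Therefore $\TT_Q\subset\TT_{Q'}$ whenever $Q'\subset Q$. Since $X$ is connected and $\xi_0\in\TT_{s_0}$, all the $\TT_Q$ lie in $\TT$. By the definition of $\rho$, we have $\rho(\TT_Q)\subset st(Q)$.

Construct $\sigma$ by induction on the skeleta of the barycentric subdivision of $X$, sending $s_0$ to $\xi_0$ and the simplex $Q_0\subset\dots\subset Q_k$ into $\TT_{Q_0}$. Both $\rho\circ\sigma$ and the identity send this simplex into $st(Q_0)$. The same induction gives a homotopy between them.
\end{proof}

By Gray's theorem, $f\mapsto f_*\xi_0$ is a fibration $Diff(H)\to\TT$ with fiber $Cont(H,\xi_0)$. Since $Diff(H)$ is contractible, $\pi_1(\TT,\xi_0)\cong\pi_0(Cont(H,\xi_0))$. For $g\in G=\pi_1(X,s_0)$, we let $[f_g]$ be the class which corresponds to $\sigma_*g$.

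\section{The Locking Lemma}\label{locking}

Let $Y_0$ and $Y_1$ be the standard handlebodies obtained from $Y$ when its disk is false and true, respectively. Since $w=1$ at $s_0$, we have $(Y,\xi_0)=Y_1$. The positive region of $\bdry Y_1$ is a once-punctured torus. Push it into the interior along a contact vector field to obtain $\Sigma$, and let $T=\bdry\Sigma$. This is a transverse knot with self-linking number $-\chi(\Sigma)=1$. It represents the commutator of a basis of the free factor $\pi_1(Y)\subset\pi_1(H)$.

\begin{lemma}[Locking Lemma]
Let $\xi_t$ be a path in $\TT$ which starts at $\xi_0$ and along which $T$ stays transverse. Then $\rho_w(\xi_t)=1$ for all $t$.
\end{lemma}

\begin{proof}
Let $Y_i'$ be $Y_i$ without its second handle. It is a standard neighborhood of a Legendrian knot. By (\ref{arcs}), the dividing curve runs from $1$ directly to $4$ on $\bdry Y_1'$, and runs through $1,6,3,4$ on $\bdry Y_0'$. These paths differ by a loop which separates the feet of the first handle, i.e., by a meridian. So the contact framings of the two cores differ by one. Removing a bypass embeds $Y_0'$ in $Y_1'$, hence the framing of $Y_1'$ is the larger. Note that $\Sigma$ contains a nonseparating curve $a$ which is isotopic to the core, and whose surface framing is this larger one.

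Embed $Y_0'$ in the standard $S^3$ as a neighborhood of the unknot with $tb=-1$. Extend the embedding to $Y_0$ by running the second handle along a Legendrian arc. Then $a$ becomes an unknot with surface framing $0$. Surgering $\Sigma$ along $a$ in the 4-ball shows that the smooth knot $T$ becomes slice.

Suppose now that, for some $\xi_t$, the neck of $w$ has a section of value $0$. This section cuts off a tight handlebody which contains $\Sigma$ and has the dividing set of $Y_0$. Up to an invariant collar it is $Y_0$. The self-linking number of $T$ is constant along the path, so we obtain a slice transverse knot in the standard $S^3$ with self-linking number $1$. This contradicts the slice-Bennequin inequality $sl\leq 2g_4-1$ \cite{Ru}.
\end{proof}

\begin{lemma}\label{smooth}
A diffeomorphism $h$ of $H$ with $h(T)=T$ is isotopic to the identity through diffeomorphisms which preserve $T$.
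\end{lemma}

\begin{proof}
Since $h$ acts trivially on $\pi_1(H)$, it preserves the orientation of $T$. It also preserves the Seifert framing, so we may assume that it is the identity on a tubular neighborhood $N(T)$. Let $H^\circ=H\setminus int(N(T))$; this manifold is irreducible and aspherical.

$\Sigma$ is parallel to a punctured torus $\Sigma'\subset\bdry H$, and $\bdry H\setminus\Sigma'$ carries all of $\pi_1(H)$. Cutting along the annulus from $\gamma=\bdry\Sigma'$ to $T$, we find
$$\pi_1(H^\circ)=\pi_1(H)*_{\langle\gamma\rangle}(\langle\gamma\rangle\times\langle\mu\rangle),$$
where $\mu$ is a meridian. The image of $\pi_1(\bdry H)$ contains $\pi_1(H)$ and $\mu\,\pi_1(Y)\mu^{-1}$, and $h_*$ fixes it pointwise. Since $\pi_1(Y)$ has trivial centralizer, $h_*\mu=\mu$. Thus $h_*=id$.

It follows that an arc from $\bdry H$ to $\bdry N(T)$ differs from its image by an element which centralizes $\langle\gamma,\mu\rangle$. Such an element lies in $\langle\gamma,\mu\rangle$, and we cancel it by rotating $N(T)$. By asphericity, $h|_{H^\circ}$ is then homotopic to the identity rel $\bdry H^\circ$. Hence it is isotopic to the identity rel $\bdry H^\circ$ \cite{Wa,Ha1}.
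\end{proof}

\begin{proof}[Proof of Theorem~\ref{handlebody}]
Suppose $f_g(T)$ is transversely isotopic to $T$. By isotopy extension, $f_g$ is contact isotopic to some $h$ with $h(T)=T$. Let $h_t$ be the smooth isotopy from Lemma~\ref{smooth}. The loop $\xi_t=(h_t)_*\xi_0$ represents $\sigma_*g$, and $T$ is transverse to each $\xi_t$. By the Locking Lemma, $\rho(\xi_t)$ lies in $X\cap\{w=1\}$. It lies in the component of $s_0$, because $\rho(\xi_0)\in st(s_0)$. This component is contractible by Lemma~\ref{circuit}. Hence $\rho_*\sigma_*g=1$, and $g=1$ by Proposition~\ref{section}.
\end{proof}

\section{The Absorption Lemma}\label{absorb}

We turn to Theorem~\ref{embedding}. The idea of exhausting planes in a cover by disks with transverse boundary comes from Colin's gluing theorems \cite{Co}. We need the stronger conclusion that what is glued on can be absorbed.

A {\em ribbon} is a compact connected surface $S$ with $\bdry S\neq\emptyset$, whose characteristic foliation (for one orientation of $S$) points out along $\bdry S$, is Morse--Smale without closed leaves, and has only positive singularities. A neighborhood of $S$ then has a contact form $dz+\lambda$, where $\lambda$ is a Liouville form on $S$. Let $\nu$ be the Liouville vector field and $\nu^t$ its flow. For any function $h$ with $0<h'\leq 1$, the {\em compression}
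\begin{equation}\label{compress}
(x,z)\mapsto(\nu^{\log h'(z)}(x),h(z))
\end{equation}
is a contact embedding of $S\times\R$ into itself.

\begin{lemma}\label{exhaust}
Let $\widetilde S$ be a connected cover of a ribbon, with finitely generated fundamental group. Every compact subset of $int(\widetilde S)$ lies in the interior of a ribbon $S'\subset int(\widetilde S)$ with $\pi_1(S')\cong\pi_1(\widetilde S)$.
\end{lemma}

\begin{proof}
The sources and the stable separatrices form a locally finite spine of $\widetilde S$. The leaves through the compact set come from finitely many singular points. Choose a finite connected subgraph which contains them and carries $\pi_1(\widetilde S)$. A thin neighborhood of it is a ribbon. Its forward flow, slowed down near $\bdry\widetilde S$, eventually covers the compact set.
\end{proof}

\begin{lemma}[Absorption Lemma]
Let $K$ be a standard handlebody, and $S\subset\bdry K\setminus\Gamma_{\bdry K}$ a ribbon with $\pi_1(S)\cong\pi_1(K)$. Then $K$ has a contact embedding into any neighborhood of $S$ in $K$, which is the identity near $S$.
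\end{lemma}

\begin{proof}
Let $\widehat S$ be the completion of $S$, with $\lambda=s\,d\theta$ on the ends $\{s\geq1\}$, and let $S_\delta=S\cup\{s\leq 1+\delta\}$. After possibly reversing the coorientation, we may take the given neighborhood to be $(S_\delta\times[0,\varepsilon],dz+\lambda)$. Round its corners to obtain $K'\subset\widehat S\times\R$, with $\bdry K'$ transverse to the contact vector field $v=\nu+(z-{\varepsilon\over2})\bdry_z$. Since $K$ is a product sutured manifold, there is a diffeomorphism $K\to K'$ which is the identity near $S$ and matches the dividing sets.

We first embed $K$ in $\widehat S\times\R$. In the flow coordinates $\bdry K'\times\R$ of $v$, write the contact form as $\beta_0+u\,dt$. The characteristic foliation of $\bdry K$ is given by a form $\beta_1$ for which $\beta_1+u\,dt$ is also contact. We may assume that $\beta_1=\beta_0$ near $S$. Indeed, the two forms are positively proportional on a collar just outside $S$. As we move out through this collar, let $\eta$ increase from $0$ to $1$, and then let $\chi$ decrease from $1$ to $0$. The contact condition $u\,d\beta+\beta\wedge du>0$ is linear in $\beta$, and $u\,d\eta\wedge\beta_1\geq0$ because $\eta$ increases along $\nu$. So we can replace $\beta_1$ by $\chi\beta_0+C\eta\beta_1$ with $C$ large.

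Apply Moser's method to the linear path from $\beta_0$ to $\beta_1$, as in the proof of the Flexibility Theorem. This yields a graph in $\bdry K'\times\R$ which agrees with $\bdry K'$ near $S$ and has the characteristic foliation of $\bdry K$. It bounds a standard handlebody, which is contactomorphic to $K$ by a map equal to the identity near $S$. We identify the two. An orbit of $v$ which leaves $K$ never returns, so $K\cap(S_{\delta'}\times\R)\subset\{z\geq0\}$ for some $0<\delta'<\delta$.

Next we lift the rest of $K$. If $g'=sk'$, then
$$(\theta,s,z)\mapsto(\theta-k(s),s,z+g(s))$$
preserves $dz+s\,d\theta$. Take $g\geq0$, with $g=k=0$ near $S$ and $g$ a large constant outside $S_{\delta'}$. Afterwards $K\subset\{z\geq0\}$ and $K\cap\{z=0\}\subset S_{\delta'}$. By compactness, $K\cap\{z\leq\varepsilon'\}$ lies over $S_\delta$ for some $0<\varepsilon'<\varepsilon$. Finally apply (\ref{compress}), with $h(z)=z$ near $0$ and $h'$ very small for $z\geq\varepsilon'$. This brings $K$ into $S_\delta\times[0,\varepsilon]$.
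\end{proof}

\begin{defn}
A {\em wall} in an open contact manifold is a properly embedded $\R^2\times[0,1]$. It is {\em thick} if, for every compact set $C$, there are a plane $\Pi$ in the interior of the wall, properly isotopic there to $\R^2\times\{{1\over2}\}$, and a ribbon disk $D\subset\Pi$ with $C\cap\Pi\subset int(D)$.
\end{defn}

By Lemma~\ref{exhaust}, a collar of the universal cover of the interior of a ribbon is thick.

\begin{lemma}[Pruning]
Let a locally finite family of disjoint thick walls cut an open contact manifold into a tree of pieces. We regard each piece as containing the interiors of the adjacent walls, and we call one piece the root. Suppose every other piece is tight, and becomes a half-space when it is cut off along the wall which leads to the root. Then the manifold collapses to the root.
\end{lemma}

\begin{proof}
A compact set $C$ lies in a finite rooted subtree of pieces. Take a leaf, and choose $\Pi$ and $D$ in the wall which leads from it to the root. In the half-space beyond $\Pi$ choose a ball $K$ which contains that part of $C$, and which meets $\Pi$ in a ribbon disk slightly larger than $D$. For generic $K$ the boundary is Morse--Smale, hence convex with a dividing set disjoint from $D$. The Absorption Lemma embeds $K$ in a collar of $D$ on the same side of $\Pi$, inside the wall. Extend this embedding by the identity on the other side. We have removed one piece from the subtree, and we conclude by induction.
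\end{proof}

\begin{rmk}
Our non-root pieces will be interiors of universal covers of Haken manifolds, and the walls will come from incompressible boundary surfaces. The half-space condition is then automatic, since such a cover embeds in the closed 3-ball with its interior onto the open ball \cite{Wa}.
\end{rmk}

We will need two facts about contact forms $dz+\beta_z$, where $\beta_z$ is a family of 1-forms on a surface. The first is well known.

\begin{lemma}\label{horizontal}
If $P$ is a compact surface with $\chi(P)\leq0$ and $\beta_z$ is bounded independently of $z\in\R$, then $(P\times\R,dz+\beta_z)$ is universally tight.
\end{lemma}

\begin{proof}
Parallel transport is complete. Over a rectangle in $\widetilde P$ with coordinates $(x,y)$, transport along the $y$-lines puts the structure in the form $dz+f\,dx$ with $\bdry_yf\neq0$. Then $(x,f,z)$ is an embedding into the standard $\R^3$.
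\end{proof}

\begin{lemma}\label{triangle}
Let $dz+\beta_z$ be a tight contact form on $\R^2\times I$, where each $\beta_z$ has constant coefficients. Then $\R^2\times I$ is thick.
\end{lemma}

\begin{proof}
The contact condition is $\dot\beta_z\wedge\beta_z>0$. Choose $z_1<z_2$ in $int(I)$, so that $\beta_{z_1}=du$ and $\beta_{z_2}=dv$ are independent and the intermediate $\beta_z$ are positive combinations of them. Let $\Delta$ be a triangle whose successive sides in the $(u,v)$-plane are
$$n(-2,1),\qquad n(1,1),\qquad n(1,-2).$$
Since $dv\wedge du>0$, this is the boundary orientation. Lift the first side to the level $z_2$, descend linearly to $z_1$ along the second, stay at $z_1$ along the third, and climb back vertically. For large $n$ this loop is positively transverse. Round the corners of $\Delta$ and spread the climb over the last corner, so that the loop becomes a graph over $\bdry\Delta$.

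Extend it to a generic graph $\Pi$ over $\R^2$. All singularities of a graph are positive, and the disk over $\Delta$ has no closed leaf by tightness. So this disk is a ribbon. Such triangles exhaust $\R^2$.
\end{proof}

\section{Stacking handlebodies}

Let $H$ be as in Theorem~\ref{embedding}. In this section we bury $H$ in a sutured manifold whose top and bottom contain no nontrivial element of $\pi_1(H)$.

Add a collar to $H$; all changes of the boundary will take place there. Let $U$ be the $S^1$-invariant solid torus over a disk with two dividing arcs. It is universally tight. Attach contact 1-handles to $H\sqcup U$ to get a handlebody $M'$ with connected dividing set. Let $M$ be the boundary connected sum of $M'$ and a standard $T_0\times I$, where $T_0$ is a once-punctured torus. Its dividing set $\Gamma$ is connected.

Choose a system of meridian disks which cuts $M$ into balls and includes the cocores of all the 1-handles. By the Flexibility Theorem, we may assume that these disks are convex with Legendrian boundary, and that the components $R_\pm$ of $\bdry M\setminus N(\Gamma)$ are ribbons. We call $R_\pm$ and their lifts {\em pages}.

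\begin{lemma}\label{M}
$M$ is universally tight and $M_H$ collapses to $\widehat H$. The pages are incompressible and $H_1(M,R_\pm)\neq0$. The subgroup $\langle\Gamma\rangle\subset\pi_1(M)$ is malnormal, and none of its nontrivial elements is conjugate into $\pi_1(M')$.
\end{lemma}

\begin{proof}
A compact subset of $M_H$ lies in the result of attaching finitely many tight balls to $H$, each by one contact 1-handle. Such an attachment only adds an invariant collar. Likewise, a compact subset of $\widetilde M$ lies in a tight ball. The pages are incompressible because $M$ is tight \cite{HKM1}. Contact 1-handles do not change $H_1(\,\cdot\,,R_\pm)$, and this group is nonzero for $U$, since $R_\pm(U)$ is disconnected. Finally, $\pi_1(M)=\pi_1(M')*\langle x,y\rangle$ is free and $\Gamma=m[x,y]$ with $m\in\pi_1(M')$. This word is not a proper power, and the last assertions follow.
\end{proof}

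A nontrivial element of the stabilizer of a page of $\widetilde M$ is {\em special} for that page if it also preserves another page or a lift of $M'$. We view it as a loop in $R_\pm$.

\begin{claim}\label{special}
Each of $R_\pm$ contains two essential nonperipheral simple closed curves, such that every special loop can be homotoped off one of them.
\end{claim}

\begin{proof}
The disk which separates $M'$ from $T_0\times I$ meets $R_\pm$ in one arc. So the tree dual to the lifted arcs in a page embeds in the tree dual to the lifted disks, whose edge stabilizers are trivial. It follows that a loop which preserves a lift of $M'$ is homotopic into $R_\pm\cap M'$. It misses a nonseparating curve in $T_0$.

A loop which preserves two pages is one end of an essential singular annulus in $(M,R_+\cup R_-)$. By the enclosing theorem \cite{JS}, it is homotopic into the surface $\Phi\subset R_+\cup R_-$ of the characteristic pair. It suffices to show that no component of $\Phi$ is isotopic to all of $R_\pm$. Such a component would have odd Euler characteristic, so it would be one end of a product $I$-bundle, and the other end would be $R_\mp$. The rest of $M$ would be bounded by a torus and attached along an annulus with core $\Gamma$. It would be a solid torus, since $\pi_1(M)$ is free, and $\Gamma$ would be a longitude, since it is not a proper power. This contradicts $H_1(M,R_\pm)\neq0$.
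\end{proof}

Pseudo-Anosov maps have unbounded orbits in the curve complex \cite{MM}. We can therefore choose $\phi:R_+\to R_-$, preserving the ribbon orientations, so that the image of either curve in $R_+$ fills $R_-$ together with either curve in $R_-$. Let
$$W=M_-\cup_\phi M_0\cup_\phi M_+$$
be a stack of three copies of $M$, and take $H\subset M_0$. The components of the preimages of these copies in $\widetilde W$ are called {\em chambers}. They form a tree whose edges are pages. By the choice of $\phi$:
\begin{quote}
$(*)$ An element which is special for a page in both adjacent chambers is peripheral in that page.
\end{quote}

The contact structure on $W$ comes from the usual sutured gluing \cite[Section 4]{CGHH}. Trimming $M$ near $\Gamma$ creates a side annulus, near which the contact form is $dz+s\,d\theta$. We isotope $\phi$ to an exact symplectomorphism, lengthen $M_0$ along the Reeb flow beyond $R_\pm$, and glue. The added layers can be pushed back into $M_0$ by (\ref{compress}), so we will ignore them. The boundary of $W$ consists of a top $R_+$, a bottom $R_-$, and a side annulus.

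We will repeatedly use the following fact. If $\Z^2$ acts on a tree without inversions and fixes no vertex, then some nontrivial element fixes a line pointwise.

\begin{prop}\label{W}
$W$ is irreducible, and $R_\pm$ and $H$ are $\pi_1$-injective in $W$. Moreover:
\be
\item A nontrivial element of $\pi_1(H)$ preserves only one lift of $H$ in $\widetilde W$, and no lift of the top, bottom or side of $W$.
\item $\pi_1(W)$ contains no $\Z^2$.
\item $W$ is universally tight and $W_H$ collapses to $\widehat H$.
\ee
\end{prop}

\begin{proof}
The first assertion holds because the pages are incompressible.

(1) Let $1\neq g\in\pi_1(H)$. In its own chamber $g$ preserves only one lift of $H$, since $\pi_1(H)$ is a free factor. Suppose $g$ preserves a page of this chamber. Then it is special for that page, and it is not peripheral by Lemma~\ref{M}. By $(*)$, it preserves no other page and no lift of $M'$ in the adjacent chamber. This proves (1), since each lift of the side is adjacent to a unique lift of the top.

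(2) Chamber stabilizers are free. So if (2) failed, some $g\neq1$ would fix a line of chambers. By $(*)$, $g$ is peripheral in each page along the line. The line enters and leaves a lift of $M_+$ through two distinct lifts of $R_-$, or similarly for $M_-$. Hence $g$ preserves two distinct lifts of $\Gamma$ in one chamber. This contradicts the malnormality of $\langle\Gamma\rangle$.

(3) Cut $int(\widetilde W)$ along the pages. Pruning shows that it is tight.

Now cut $int(W_H)$ along the pages, and take $(M_0)_H$ as the root. By the proof of (1), every page and piece is simply connected, except possibly the root and those adjacent to it. Prune all the simply connected branches. A remaining non-root piece is a cover $\overline M$ of $M_\pm$, attached along a page $\overline R$ with $\pi_1(\overline R)\cong\pi_1(\overline M)$. This group is finitely generated, being the intersection of two finitely generated subgroups of the free group $\pi_1(M_0)$. Again by the proof of (1), all the lifts of $M'$ in $\overline M$ are simply connected.

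Given a compact set $C$, Lemma~\ref{exhaust} provides a ribbon $S\subset\overline R$ which carries $\pi_1(\overline R)$ and contains $C\cap\overline R$ in its interior. The lifted meridian disks cut the untrimmed $\overline M$ into balls. Let $K$ be a finite connected union of these balls which contains a neighborhood of $S\cup(C\cap\overline M)$, with its edges rounded. The lifted cocores alone cut $K$ into balls, so $K$ is standard. The Absorption Lemma moves $K$ into a collar of $S$. Only finitely many pieces meet $C$, so $W_H$ collapses to $(M_0)_H$, and hence to $\widehat H$.
\end{proof}

\section{Closing up the manifold}\label{closing}

We first close up the top and bottom of $W$, and then glue them to each other.

\subsection{Closing the pages}

On $\T^2\times\R$, with $\T^2=\R^2/\Z^2$, consider
$$\alpha_0=dz+\cos z\,dx-\sin z\,dy.$$
It is invariant under the screw motion $\tau(x,y,z)=(y,-x,z+{\pi\over2})$. For $z_1=0$ and $z_2={\pi\over2}$, the triangles of Lemma~\ref{triangle} have integral sides. Put their vertices in $p+\Z^2$ for a fixed generic point $p$. Their sides then project to three closed geodesics which miss the origin.

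\begin{lemma}
There is a $\tau$-invariant contact form $\alpha=dz+\beta_z$ which agrees with $\alpha_0$ over a neighborhood of these geodesics, and equals $dz+cr^2d\theta$, $c>0$, over a neighborhood of a disk $D_0$ about the origin.
\end{lemma}

\begin{proof}
Change the vertical coordinate by parallel transport along rays from the origin, and cut this change off outside a small disk. Near the origin the structure becomes $dz+f\,d\theta$, where $f/r^2$ is smooth and positive and $\bdry_rf>0$ for $r>0$. Replace $f$ by $\chi f+(1-\chi)cr^2$, with $c$ small and $\chi(r)$ increasing from $0$ to $1$. Both steps commute with $\tau$.
\end{proof}

By Lemma~\ref{horizontal}, $\alpha$ is universally tight. Put $P=\T^2\setminus int(D_0)$. Extend $W$ by $R_+\times[0,\infty)$ and $R_-\times(-\infty,0]$ to get $W^\infty$. After scaling its contact form, we can glue it in place of $D_0\times\R$. This gives
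$$N^\infty=(P\times\R)\cup W^\infty.$$

Let $F_0\subset\T^2\times\R$ be a generic graph which is horizontal over $D_0$. It is Morse--Smale, hence convex, and it is divided by parallel essential curves which miss $D_0$. For a large integer $m$, obtain $F_-$ from $\tau^{-m}F_0$ and $F_+$ from $\tau^{m+1}F_0$ by replacing $D_0$ with $R_-$ and $R_+$, respectively. These closed surfaces in $N^\infty$ are convex, with the same dividing curves as before. Let $\gamma_\pm\subset F_\pm$ be a dividing curve. Since $2m+1$ is odd, $\gamma_+$ and $\gamma_-$ are independent in $H_1(\T^2)$.

Let $N\cong W\cup(P\times I)$ be the compact region between $F_-$ and $F_+$. It is irreducible and has incompressible boundary.

\begin{prop}\label{N}
$N$ is universally tight, $N_H$ collapses to $\widehat H$, and $\pi_1(N)$ contains no $\Z^2$. A nontrivial element of $\pi_1(H)$ preserves only one lift of $H$ in $\widetilde N$, and no lift of $F_\pm$.
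\end{prop}

\begin{proof}
Consider the tree of $\pi_1(W)*_{\langle\Gamma\rangle}\pi_1(P)$. Since $\langle\Gamma\rangle$ is malnormal in $\pi_1(P)$, no nontrivial element fixes a line. With Proposition~\ref{W}(2), this excludes $\Z^2$. By Proposition~\ref{W}(1), a nontrivial $g\in\pi_1(H)$ fixes just one vertex. If $g$ preserved a lift of $F_\pm$, the subtree met by that lift would contain this vertex, and $g$ would preserve a lift of the top or bottom of $W$. This is impossible.

Cut the universal cover of $N^\infty$, and also $(N^\infty)_H$, along the lifts of a collar of the side of $W^\infty$. These are walls with contact form
$$dz+s\,d\theta=ds+\big(d(z-s)+s\,d\theta\big),\qquad (z-s,\theta)\in\R^2.$$
They are thick by Lemma~\ref{triangle}. The pieces over $P\times\R$ are tight by Lemma~\ref{horizontal}, and compact subsets of the pieces over $W^\infty$ can be compressed into covers of $W$. Now apply the Pruning Lemma and Proposition~\ref{W}(3).
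\end{proof}

\subsection{Gluing the top to the bottom}

Let $S_\pm\subset F_\pm$ be the component of the positive region which contains $R_\pm$. Its complement is an annulus with core $\gamma_\pm$. Let $\psi:F_+\to F_-$ be any diffeomorphism which agrees with $\tau^{-2m-1}$ near this annulus.

We use $\psi$ to identify $F_\pm$ with a single surface $F$. The two characteristic foliations have the same dividing set, so they come from invariant contact forms $\beta_\pm+u\,dz$ with the same function $u$. A sufficiently slow linear interpolation from $\beta_+$ to $\beta_-$ is then a contact form on $F\times[0,l]$. Gluing this layer to $N$ gives a closed contact manifold $(V,\xi)$.

\begin{prop}\label{V}
$\xi$ is universally tight, $\pi_1(H)$ is malnormal in $\pi_1(V)$, and $V_H$ collapses to $\widehat H$.
\end{prop}

\begin{proof}
Since $m$ is large, $N$ contains, in each of the two product ends of $N^\infty$, a slab $F\times[2\pi j-\varepsilon,2\pi j+{\pi\over2}+\varepsilon]$ with $j\in\Z$. These two slabs cut $V$ into a piece contained in $N$ and a piece $O\cong F\times I$.

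We first show that $O$ is universally tight. The level surfaces of the gluing layer have only positive singularities: we have $u>0$ on $S_\pm$, and the foliation does not change elsewhere. Continue $O$ downward by the product model of the upper end of $N^\infty$, and upward by that of the lower end. We obtain $F\times\R$, fibered by surfaces with only positive singularities which are horizontal outside a compact set. By a partition of unity, there is a vector field positively transverse both to these surfaces and to $\xi$, and equal to $\bdry_z$ outside a compact set. Use it to trivialize the fibration and apply Lemma~\ref{horizontal}.

Next we show that the universal cover of a slab is thick. Let $F'$ be the $\Z^2$-cover of $F$ which is obtained from $\R^2$ by replacing each translate of $D_0$ with a page. A compact subset of the universal cover of the slab lies over a compact connected $C\subset\widetilde F$. Choose one of our triangles $\Delta$ which surrounds the image of $C$ in $F'$. As $\alpha=\alpha_0$ over $\bdry\Delta$, the proof of Lemma~\ref{triangle} gives a graph over $\R^2$ which is a ribbon over $\Delta$. We may take it horizontal over each translate of $D_0$. Replace these disks with pages, and perturb to break saddle connections. We get a graph over $F'$ whose part over $\Delta$ is a $\pi_1$-injective ribbon $S$. The lift of this graph is a plane $\Pi$, and the part of $\Pi$ over $C$ lies in one copy of the universal cover of $S$. Lemma~\ref{exhaust} supplies the required disk.

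Pruning now shows that $\widetilde V$ is tight. By Proposition~\ref{N}, a nontrivial element of $\pi_1(H)$ preserves no lift of $F$. Therefore $\pi_1(H)$ is malnormal, and all the walls and non-root pieces of $V_H$ are simply connected. Pruning collapses $V_H$ to $N_H$, and hence to $\widehat H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embedding}]
It remains to choose $\psi$ so that $V$ is hyperbolic. Call a loop in $F_\pm$ {\em special} if it is one end of an essential singular annulus in $(N,\bdry N)$. The essential loops in the two copies of $P$ are special.

By Proposition~\ref{N}, $\pi_1(F_\pm)\neq\pi_1(N)$, so $N$ is not an $I$-bundle. Its characteristic surface therefore has a boundary curve $c_\pm\subset F_\pm$, and every special loop can be homotoped off $c_\pm$ \cite{JS}. In particular $c_\pm$ can be isotoped into $S_\pm$. It is not peripheral there, since some loop in $P$ crosses $\gamma_\pm$ essentially. Choose $\psi$ so that $\psi(c_+)$ and $c_-$ fill $S_-$. A loop in $F$ which is special on both sides is then a power of $\gamma_-=\psi(\gamma_+)$.

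Suppose $\pi_1(V)$ contains $\Z^2$. By Proposition~\ref{N}, some $g\neq1$ fixes a line in the tree dual to the lifts of $F$. In a copy of $\widetilde N$ on this line, $g$ preserves two boundary planes, and in each of them it is a power of $\gamma_+$ or $\gamma_-$. In the tree of $\pi_1(W)*_{\langle\Gamma\rangle}\pi_1(P)$, such an element fixes just one vertex, a lift of $P\times I$. The two planes must contain the top and the bottom of this lift. So the image of $g$ under $\pi_1(N)\to H_1(\T^2)$ is a nonzero multiple of both $\gamma_+$ and $\gamma_-$, a contradiction.

Thus $V$ is a closed Haken manifold whose fundamental group contains no $\Z^2$. It is hyperbolic by Thurston's theorem \cite{Th}.
\end{proof}

By the First Reduction, Theorem~\ref{group} is proved.

\section{Reduction to the word problem}\label{word}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Novikov--Boone theorem \cite{Ro}, there is a finitely presented group $G$ with unsolvable word problem. Take $(V,\xi)$, $T$ and $f_g$ from Theorem~\ref{group}, and a Legendrian knot $L$ with push-off $T$. Fix a contact surgery diagram for $(V,\xi)$ \cite{DG}. We must pass effectively from a word to a front.

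$V$ is a union of standard neighborhoods of two Legendrian graphs \cite{Gi2}. Hence there are a Darboux ball $B$ and a system $\Theta$ of Legendrian arcs with ends on $\bdry B$, such that every Legendrian knot can be isotoped into a thin neighborhood of $B\cup\Theta$. Sliding its crossings and cusps along the arcs into $B$, we put the knot in the form $\Theta(A)$: a front tangle $A$ in $B$, joined up by parallel Legendrian copies of the arcs.

Let $f_1,\dots,f_r$ represent the generators of $G$ and their inverses. After contact isotopies, each $f_i$ is the identity on $B$, and $B$, $\Theta$ and $\Theta_i=f_i(\Theta)$ can all be drawn in the diagram. These finitely many pictures are fixed data. The knot $f_i(\Theta(A))$ is Legendrian isotopic to $\Theta_i(A)$, and the fronts of $\Theta(A)$ and $\Theta_i(A)$ can be computed from $A$.

Suppose that an algorithm decides Legendrian isotopy among the knots with the smooth type and classical invariants of $L$. Two fronts represent isotopic knots exactly when they are related by Legendrian Reidemeister moves and slides over the surgery curves, so we can enumerate all the fronts of a given knot $L'$. Searching through them, we find one of the form $\Theta(A)$, and then $\Theta_i(A)$ is a front of $f_i(L')$. By iteration we compute a front of $f_g(L)$ from any word for $g$. Comparing it with $L$ decides whether $g=1$, a contradiction. Comparing the push-offs of the same fronts proves the transverse case.
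\end{proof}

\end{document}
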